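\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Ass}[Thm]{Assumption}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
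{\Large\bf Joint diffusion and energy exchange\\ of hard disks in a periodic Lorentz channel}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the diffusive scaling limit of any finite number of small hard disks that collide elastically in a periodic Lorentz channel with finite horizon. The dynamics is deterministic, and the masses and the diameter stay fixed. The limit consists of Brownian particles whose energies, and hence diffusivities, are redistributed whenever two of them meet. For two disks the relative motion is a Walsh Brownian motion on a continuum of rays, and the occupation times of the energy obey multidimensional arcsine laws. This solves the joint diffusion problem for small Lorentz disks in dimension one, where the method of Pajor-Gyulai and Sz\'asz fails even for a stochastic model.
\end{abstract}

\section{Introduction}

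A particle moving among periodic convex scatterers with finite horizon converges, under diffusive scaling, to a Brownian motion. This is the theorem of Bunimovich--Sinai \cite{BS} and Bunimovich--Sinai--Chernov \cite{BSC}. If the particle has speed $s$, its horizontal coordinate $\bar q$ satisfies
\[
 \big(L^{-1}\bar q(L^2t)\big)_{t\ge0}\Longrightarrow\big(\sigma\sqrt s\,B(t)\big)_{t\ge0},\qquad L\to\infty,
\]
where $B$ is a standard Brownian motion and $\sigma>0$ depends only on the scatterers. The \emph{joint diffusion problem} asks for the corresponding limit of several disks that also collide with each other. Such collisions are rare. But each one changes the speeds, and therefore the diffusivities, by an amount of order one.

Sz\'asz \cite{Sz} first studied joint diffusion, for tagged particles in a gas of colliding points on the line. For Lorentz disks the problem was taken up by Pajor-Gyulai--Sz\'asz \cite{PS}, who replaced the disks by random walks.

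\begin{Ex}[two colliding random walks in the plane \cite{PS}]
Two random walks with internal states move on $\bZ^2$, with jump rates $s_1,s_2$ such that $s_1^2+s_2^2=1$. The rates are resampled when the walks meet. With probability tending to one, the last meeting before time $t$ occurs at a time $o(t)$. The limit law of the positions is a mixture, over $(s_1,s_2)$, of products of Gaussian laws.
\end{Ex}

They also discuss higher dimensions, and they point out in \S2.3 of \cite{PS} that their method breaks down in dimension one. In a channel there are about $\sqrt t$ collisions up to time $t$, and they go on throughout the macroscopic evolution. The mechanical model has the further difficulty that standard pairs are hard to control through a collision of two moving disks; see \S4.2.2 of \cite{BGST}. Among the closest mechanical results, Dolgopyat--Sz\'asz--Varj\'u \cite{DSV} treat one particle with a local perturbation, and Chernov--Dolgopyat \cite{CD} treat two particles whose mass ratio tends to infinity.

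Here we solve the problem in a channel, for the mechanical model and any number of disks. The case of two disks already shows the main phenomena.

\begin{Ex}[two hard disks in a channel]
Let the squared speeds be $e(t)$ and $1-e(t)$, and let $r(t)$ be the difference of the horizontal coordinates. Take any absolutely continuous initial law that avoids a certain invariant set of finite measure (see Theorem \ref{thm:two}). The pair $(\sgn r,e)$ can change only when $|r|$ is small, so it labels a \emph{ray}, and the region of small $|r|$ is a \emph{junction}. After rescaling, $|r|$ together with this label converges to a Walsh Brownian motion, up to a linear change of scale on each ray.

Liouville measure makes $e$ uniform on $[0,1]$. Nevertheless the law of $e(t)$ converges to the law with density proportional to
\[
 \big(\sqrt e+\sqrt{1-e}\big)^{1/2}.
\]
Time averages of the energy stay random. For instance, for $a\in[0,1]$,
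\[
 \bP\bigg[\frac1t\int_0^t1_{\{e(u)>1/2\}}\,du\le a\bigg]\to\frac2\pi\arcsin\sqrt a,\qquad t\to\infty.
\]
\end{Ex}

Walsh Brownian motion and its occupation times were studied by Barlow--Pitman--Yor \cite{BPY1,BPY2}. Sera--Yano \cite{SY} proved multiray arcsine laws for infinite ergodic transformations with finitely many rays, assuming precompactness of the entrance densities. Sera \cite{Se} proved a functional version for intermittent interval maps. Our system is invertible and has a continuum of rays, and we do not assume its ergodicity.

We never compute the transition law at the junction. We show that time averages forget the state there, and we then read off the weights of the rays from the invariance of the measure. This principle is used in \cite{TZ,SY} for infinite ergodic transformations and in \cite{FW,HM} for diffusions. To apply it we add very small random kicks, and we prove by shadowing that they do not affect the limit; compare \cite{OW} for hyperbolic systems. We also use the monotone quadratic form of semi-dispersing billiards \cite{Wo}, Hopf's argument, the convexity of length (as in \cite{BFK}), and Gordin's martingale approximation \cite{Go}.

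Section \ref{sec:main} describes the limit process and states the theorems. Section \ref{sec:kick} introduces the kicks. Sections \ref{sec:inv} and \ref{sec:bound} study two disks: the former shows that almost invariant functions are almost constant away from the junction, and the latter treats the junction. The two limit theorems are proved in Sections \ref{sec:pf} and \ref{sec:pf2}.

\section{Main results}\label{sec:main}

\subsection{Notations and assumptions}

\begin{Ass}\label{ass}
The table $Q$ is obtained from $\bR^2/\bZ^2$ by removing finitely many open convex sets with disjoint closures. Their boundaries are $C^\infty$ and have positive curvature. The lengths of straight segments in $Q$ are bounded.
\end{Ass}

This assumption is in force throughout. The \emph{channel} $\widetilde Q$ is the lift of $Q$ to $\bR\times(\bR/\bZ)$. It is the region available to the centre of a disk. For $0<d<1/2$, the phase space of $N$ disks of diameter $d$ and equal mass is
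\[
 \Big\{(q,v)\in\widetilde Q^N\times\bR^{2N}\;;\;\dist(q_i,q_j)\ge d\ (i\ne j),\ \sum_i|v_i|^2=1\Big\}.
\]
Free flight and elastic collisions define, almost everywhere, a flow $\Phi_t$ that preserves Liouville measure. We write $s_i=|v_i|$ and $e_i=s_i^2$, and call $e_i$ the \emph{energy}. A bar denotes the horizontal component.

For one disk at unit speed, we denote the flow by $\phi_t$ and the phase spaces over $Q$ and $\widetilde Q$ by $\Omega$ and $\widetilde\Omega$. Liouville measure $m_1$ is normalized by $m_1(\Omega)=1$. By \cite{BS,BSC,BDL},
\[
 \sigma^2:=2\int_0^\infty m_1(\bar v\cdot\bar v\circ\phi_t)\,dt\in(0,\infty).
\]
The unit speed state of disk $i$ is $z_i=(q_i,v_i/s_i)$.

Let $X$ be the phase space of two disks modulo simultaneous integer translations along the channel. On $X$ put
\[
 r=\bar q_1-\bar q_2,\qquad e=e_1,\qquad\theta=(\sgn r,e)\in\Theta:=\{+,-\}\times[0,1].
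\]
Liouville measure $m$ on $X$ is infinite. We normalize it to equal $m_1\times m_1\times de$ on $\{|r|>1\}$. Define a probability measure on $\Theta$ by
\begin{equation}\label{beta}
 \beta(\pm,de)=\mathrm{const}\cdot\big(\sqrt e+\sqrt{1-e}\big)^{1/2}de .
\end{equation}
The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Brownian particles exchanging energy}

Let $\Sigma=\{e\in[0,1]^N;\sum e_i=1\}$ and
\[
 \cS=\Big\{\Big(y,\sum_ie_i\delta_{y_i}\Big)\;;\;y\in\bR^N,\ e\in\Sigma\Big\},
\]
with the weak topology on the second component. This space is locally compact. When particles coincide, it records only their total energy. Let $\pi$ be the image on $\cS$ of Lebesgue measure on $\bR^N\times\Sigma$. Let $\cC$ consist of the compactly supported continuous functions on $\cS$ that are Lipschitz in $y$, uniformly in $e$. Put
\[
 \cE(f,g)=\frac{\sigma^2}2\int\sum_i\sqrt{e_i}\;\partial_{y_i}f\,\partial_{y_i}g\,d\pi,\qquad f,g\in\cC .
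\]
This is a restriction of a direct integral over $e$ of closed forms, so it is closable. Its closure is a regular, strongly local Dirichlet form on $L^2(\cS,\pi)$.

\begin{Def}
The \emph{energy exchange diffusion} $Y(t)$ is the diffusion on $\cS$ associated with this form (see \cite{FOT}).
\end{Def}

We call a continuous function $\psi$ on $\Theta$ \emph{balanced} if
\begin{equation}\label{bal}
 \int_0^1\big(\sqrt e+\sqrt{1-e}\big)\big(\psi(+,e)+\psi(-,e)\big)de=0 .
\end{equation}
Put $\theta_{ij}=(\sgn(y_i-y_j),e_i/(e_i+e_j))$. Let $\tau_\delta$ be the first time at which $|y|\ge1/\delta$, or at which two different pairs $\{i,j\}$ satisfy $|y_i-y_j|\le\delta$. Consider the following properties of a continuous $\cS$-valued process.
\begin{itemize}
\item[(M0)] Its law at each time is absolutely continuous with respect to $\pi$. The total energy of a group of particles is constant as long as none of them meets a particle outside the group.
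\item[(M1)] The $y_i$ are local martingales with $d\langle y_i,y_j\rangle=\delta_{ij}\sigma^2\sqrt{e_i}\,dt$.
\item[(M2)] For each pair $\{i,j\}$, balanced $\psi$, $t_0\ge0$ and $\delta'>0$, the process $\psi(\theta_{ij})|y_i-y_j|$ is a local martingale from time $t_0$ until some other pair is within distance $\delta'$.
\end{itemize}
Recall that a Walsh Brownian motion $(\theta,Z)$ with spinning measure $\beta$ is a reflected Brownian motion $Z$ whose excursions carry independent labels $\theta$ of law $\beta$.

\begin{Prop}\label{prop:limit}
Fix an initial law that is absolutely continuous with respect to $\pi$.
\begin{enumerate}
\item[\rm(1)] The diffusion $Y$ satisfies {\rm(M0)--(M2)}, and $\tau_\delta\to\infty$ a.s.\ as $\delta\downarrow0$.
\item[\rm(2)] Any process satisfying {\rm(M0)--(M2)} before $\tau_\delta$ has the law of $Y$ up to $\tau_\delta$.
\item[\rm(3)] Let $N=2$ and $s_i=\sqrt{e_i}$, and put
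\[
 Z=\frac{|y_1-y_2|}{\sigma\sqrt{s_1+s_2}},\qquad V=\frac{s_2y_1+s_1y_2}{s_1+s_2}.
\]
Then $(\theta_{12},Z)$ is a Walsh Brownian motion with spinning measure $\beta$, and
\[
 dV=\sigma\big(s_1s_2/(s_1+s_2)\big)^{1/2}dB
\]
for an independent standard Brownian motion $B$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) We use the local Fukushima decomposition (\S\S5.4--5.5 of \cite{FOT}). On an open set where a group is separated from the other particles, its energy is locally in $\cC$ and has zero gradient. Together with symmetry this gives (M0). We have $\cE(y_i,g)=0$ for all $g\in\cC$. This gives (M1), and non-explosion since the brackets grow at most linearly.

Let $g\in\cC$ be supported where $e_i+e_j>0$ and only the pair $\{i,j\}$ can coincide. Integration by parts turns $\cE(\psi(\theta_{ij})|y_i-y_j|,g)$ into a multiple of the integral of $(s_i+s_j)(\psi(+,\cdot)+\psi(-,\cdot))g$ over $\{y_i=y_j\}$. There $g$ does not depend on $e_i/(e_i+e_j)$, so the integral vanishes by \eqref{bal}. This gives (M2).

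The set of $y$ at which two different pairs coincide is a finite union of subspaces of codimension two. Logarithmic cut-offs in $y$ show that it has zero capacity. Hence $\tau_\delta\to\infty$.

(2), (3) Consider first a time interval in which only particles $1$ and $2$ can meet, and write $\theta=\theta_{12}$. A function $\psi$ that is odd in the sign is balanced, so $V$ is a local martingale by (M1) and (M2). The martingales in (M2) accumulate no quadratic variation on their zero sets, and the time spent on the diagonal is zero. So all brackets can be computed off the diagonal, where $\theta$ is locally constant. We find that $V$ has the bracket stated in (3) and is orthogonal to $y_1-y_2$ and to the martingales in (M2). Normalizing $V,y_3,\dots,y_N$ gives a standard Brownian motion $\mathbf B$ in $\bR^{N-1}$.

If $h$ is continuous and $\int h\,d\beta=0$, then $h(\theta)Z$ is a local martingale by \eqref{beta}, \eqref{bal} and (M2). It\^o's formula holds with no diagonal term for functions of $(\theta,Z)$ that vanish to second order at $Z=0$: cut them off near $Z=0$ and use dominated convergence. Apply this to $\cos kZ-1$ and to $h(\theta)(\sin kZ-kZ)$. It follows that
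\[
 e^{(k^2+|\xi|^2)t/2+\mathrm i\xi\cdot\mathbf B}\cos kZ,\qquad
 e^{(k^2+|\xi|^2)t/2+\mathrm i\xi\cdot\mathbf B}\,h(\theta)\sin kZ
\]
are martingales. The same holds for a Walsh Brownian motion with an independent Brownian motion, and we continue the process by such a pair after the end of the interval. These martingales determine the conditional law of $(\theta,Z,\mathbf B)(t)$ given any earlier past. They therefore determine the law of the process, and (3) follows.

Before $\tau_\delta$, at most one pair is within distance $\delta$. Apply the above to the closest pair until another pair is within $\delta/2$, and repeat (compare \S4.6 of \cite{EK}). By continuity these stopping times do not accumulate. This proves (2).
\end{proof}

For $N=2$, part (3) with $Z(0)=V(0)=0$ also defines the diffusion \emph{started at the origin}.

\subsection{Limit theorems}

For an orbit of the $N$ disks put
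\[
 y_i^L(t)=L^{-1}\bar q_i(L^2t),\qquad Y^L(t)=\Big(y^L(t),\sum_ie_i(L^2t)\,\delta_{y_i^L(t)}\Big).
\]
For processes, $\Longrightarrow$ means convergence in law in the Skorokhod space $D([0,\infty),\cS)$.

\begin{Thm}[limit theorem for $N$ disks]\label{thm:main}
There is $d_0>0$, depending only on $Q$, such that the following holds for every $d\in(0,d_0)$ and $N\ge2$. Let $f$ be a probability density on $\bR^N\times S^{2N-1}$. Let the initial state have density proportional to $f(\bar q/L,v)$ with respect to Liouville measure. Then
\[
 Y^L\Longrightarrow Y,\qquad L\to\infty,
\]
where $Y$ is the energy exchange diffusion whose initial law is the image of $f$.
\end{Thm}

Two disks may also start at a microscopic distance from each other.

\begin{Thm}[limit theorem for two nearby disks]\label{thm:two}
Let $N=2$ and $d\in(0,d_0)$. There is a flow invariant set $\cB\subset X$ with $m(\cB)<\infty$ that has the following property. For every absolutely continuous initial law that gives no mass to $\cB$, we have $Y^L\Longrightarrow Y$, where $Y$ is started at the origin.
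\end{Thm}

\begin{Rem}
The set $\cB$ consists of bound states and is defined in \eqref{defB}. We expect it to be null, but we do not prove this. Theorem \ref{thm:main} needs no assumption about it.
\end{Rem}

\subsection{Application to occupation times of the energy}

\begin{Cor}\label{cor}
In the setting of Theorem \ref{thm:two}, the law of $\theta(t)$ converges to $\beta$ as $t\to\infty$. If $\Theta_1,\dots,\Theta_k$ partition $\Theta$ into finite unions of intervals, then
\[
 \bigg(\frac1t\int_0^t1_{\Theta_j}(\theta(u))\,du\bigg)_{j=1}^k\Longrightarrow\frac{(\xi_1,\dots,\xi_k)}{\xi_1+\dots+\xi_k},
\]
where the $\xi_j$ are independent and $\bE\exp(-\lambda\xi_j)=\exp(-\beta(\Theta_j)\sqrt\lambda)$.
\end{Cor}

\begin{proof}
At each positive time, the limit process is a.s.\ off the diagonal, and its label is a.s.\ not an endpoint of the intervals. So the continuous mapping theorem reduces both claims to Walsh Brownian motion. For that process the first is immediate and the second is the theorem of \cite{BPY2}.
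\end{proof}

\section{Small random kicks and shadowing}\label{sec:kick}

Let $n$ be a large parameter and put $\ve=e^{-\sqrt n}$. A \emph{kick} of disk $i$ translates $q_i$ by a uniform vector in $[-\ve,\ve]^2$ and rotates $v_i$ by an independent uniform angle in $[-\ve,\ve]$. It is cancelled if the result lies outside the phase space. Its Markov operator $K_i$ is symmetric with respect to Liouville measure.

In the \emph{kicked process} the disks follow the flow, and disk $i$ is kicked at rate $s_i/n$. Its semigroup $P_t$ preserves Liouville measure. With $\cX$ the derivative along the flow, the generator and its adjoint are
\[
 \cL=\cX+\sum_i\frac{s_i}n(K_i-1),\qquad\cL^*=-\cX+\sum_i\frac{s_i}n(K_i-1).
\]
They are exchanged by the reversal $v\mapsto-v$. We call a function \emph{regular} if it is locally bounded, absolutely continuous along almost every orbit (also across collisions), and has locally bounded derivative $\cX$. Dynkin's formula applies to regular functions. Since $\cL-\cX$ is bounded, the time averages
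\[
 A_Mg=\frac1M\int_0^MP_tg\,dt
\]
of a bounded $g$ are regular, and $\cL A_Mg=(P_Mg-g)/M$. Multiplying all velocities by a constant only changes the time scale of the kicked process.

\begin{Lem}[shadowing]\label{lem:shadow}
For each $N\ge1$ there is $c>0$ such that the following holds for large $n$. Let $f$ be a Lipschitz probability density on the phase space. Suppose that $T$, $\sup f$, the Lipschitz constant of $f$ and the diameter of its support are at most $\ve^{-c}$. Then the flow $(q,v)$ and the kicked process $(q',v')$, both with initial density $f$, can be coupled so that
\[
 \bP\Big[\sup_{t\le T}|q(t)-q'(t)|>\ve^c\Big]\le\ve^c,\qquad
 \sup_{t\le T}\bP\big[|v(t)-v'(t)|>\ve^c\big]\le\ve^c .
\]
\end{Lem}

\begin{proof}
Multiply $v$ by an independent factor in $[1,2]$ with a Lipschitz density on $\bR$. We then work with a Lipschitz density in all $4N$ variables. Generate the kicks by thinning: each disk has a Poisson clock of rate $3/n$, and a proposed kick is attempted if its mark $U$, uniform on $[0,3]$, is below $s_i$. Condition on all clocks, marks and proposed kicks.

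Put $\eta=\ve^a$, where $a$ is small and $c$ is much smaller than $a$. Let $0=t_0<\dots<t_J$ list the multiples of $\eta/10$ and the clock times in $[0,T+1]$. Outside an event of probability $O((T+1)\eta)$, all gaps are at least $\eta^3$.

\emph{Good orbits.} The configuration space is given by inequalities $g_\alpha(q)\ge0$, where $g_\alpha$ is the distance from a centre to a scatterer, or $\dist(q_i,q_j)-d$. Any two constraints that are simultaneously small have uniformly independent gradients. Call an orbit of the flow \emph{good} if at every time $t_k$:
\begin{itemize}
\item all $g_\alpha$ are at least $\eta^2$;
\item at most one $g_\alpha$ is below $\eta$, and that one satisfies $|\nabla g_\alpha\cdot v|\ge\eta^{1/2}$;
\item $|s_i-U|\ge\eta$ if a kick of disk $i$ is proposed.
\end{itemize}
The first two conditions exclude volume $O(\eta^{3/2})$ per unit cell. By invariance of volume, the orbit is good with probability at least $1-\eta^{1/2}\ve^{-Cc}$.

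A good orbit $x=(x_0,\dots,x_J)$, sampled at the times $t_k$, has at most one collision in each step, and its normal speed is at least $\eta^{1/2}/4$. On the ball of radius $\eta^C$ about $x_k$, the step map $S_k=\Phi_{t_{k+1}-t_k}$ has the same collision pattern, and its first two derivatives are bounded by $\eta^{-C}$. Here and below in this proof, $C$ does not depend on $a$. Near $x$ define a map on sequences of states by
\[
 F(x)=\big(q(x_0),\ (x_{k+1}-S_kx_k)_{k<J},\ q(x_J)\big).
\]

\emph{A bound for $DF^{-1}$.} Let $(\delta q_k,\delta v_k)_k$ be a vector whose largest entry has norm $D$, and let $W$ be the sum of the norms of the entries of its image under $DF(x)$. Interpolate it by the linearized flow on each step, and put $I=\int|\delta v|^2dt$.

During free flight, $(\delta q\cdot\delta v)'=|\delta v|^2$. At a collision $|\delta q|$ is preserved, and $\delta q\cdot\delta v$ increases by $2|v\cdot\mathbf n|\,\mathrm{II}(\delta p,\delta p)\ge0$. Here $\mathbf n$ is the normal, $\delta p$ is the variation of the collision point, and $\mathrm{II}$ is the second fundamental form of the convex obstacle. The jumps at the times $t_k$ and the two boundary terms are controlled by $W$. Hence
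\[
 I\le CW(D+W),\qquad|\delta q_k|\le W+\sqrt{(T+1)I},\qquad|\delta v_k|\le W+\eta^{-3/2}\sqrt I .
\]
The last bound holds because there is no collision within time $\eta^3$ of $t_k$. These inequalities give $D\le C\eta^{-3}W$. Thus $\|DF(x)^{-1}\|\le\eta^{-C}$.

\emph{The coupling.} Define $F'$ as $F$, but follow each $S_k$ by the kick, if any, that the marks prescribe at $x_{k+1}$. Near $x$, the map $F'$ is within $\ve\eta^{-C}$ of $F$ in $C^1$. For small $a$, the inverse function theorem gives $x'$ with $F'(x')=F(x)$ and $|x'-x|\le\ve\eta^{-C}\le\ve^{1/2}$. This $x'$ is a true kicked orbit, since the thinning decisions agree and no kick is cancelled.

The map $x_0\mapsto x_0'$ is injective on good initial states. Indeed, two good orbits with the same image are $2\ve^{1/2}$-close and have the same value of $F$, and $F$ is injective on a ball of radius $\eta^C$. The change of variables from a sequence to its initial state and its successive defects is unipotent. So the Jacobian of $x_0\mapsto x_0'$ is
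\[
 \det DF(x)/\det DF'(x')=1+O(\ve\eta^{-C}).
\]
As the initial density is Lipschitz, the law of $x_0'$ is within $\eta^{1/2}\ve^{-Cc}$ of the initial law in total variation. After a change on an event of that probability, $x_0'$ has exactly the initial law, for every value of the clocks and marks.

Between the times $t_k$ the positions differ by $O(\eta)$. Finally, rescale both orbits to unit energy. Their clocks then differ by $O(T\ve^{1/2})$. At a fixed time the orbit is at distance at least $\eta$ from all collisions, except with probability $\eta\ve^{-Cc}$. This gives the bound on velocities.
\end{proof}

Let $P^1_t$ and $\cL^1$ refer to one kicked disk of unit speed on $\Omega$. Define the \emph{corrector}
\[
 \chi=\int_0^{n^2}P^1_t\bar v\,dt,\qquad\text{so that}\qquad|\chi|\le n^2,\quad\cL^1\chi=-\bar v+P^1_{n^2}\bar v .
\]
Let $\varsigma(z)$ be $1/n$ times the mean square change of $\bar q+\chi$ under a kick at $z$.

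\begin{Lem}\label{lem:corr}
For bounded $g$ and $t\ge n^2$,
\[
 \|P^1_tg-m_1(g)\|_1\le C\ve\|g\|_\infty ,
\]
and the same holds for the adjoint. Moreover $m_1(\varsigma)\to\sigma^2$ as $n\to\infty$.
\end{Lem}

\begin{proof}
By Corollary 1.3 of \cite{BDL}, correlations of $\frac12$-H\"older functions under $\phi_t$ are at most $Ce^{-ct}$ times the product of their norms. Outside a boundary layer of measure $O(\ve)$, a kick turns a function bounded by $1$ into one with Lipschitz constant $O(1/\ve)$. By duality, a kick, followed by a flight of duration at least $n$ and another kick, has norm at most $C\ve+C\ve^{-2}e^{-cn}\le C\ve$ from mean zero functions in $L^\infty$ to $L^1$. Such a pattern occurs before time $n^2$ with probability $1-O(e^{-cn})$. All other flights and kicks preserve the mean and contract both norms. This proves the first claim.

Let $t=n^{10}$. In equilibrium, $\bar q(t)-\bar q(0)$ differs by $O(n^2)$ in $L^2$ from a martingale of variance $t\,m_1(\varsigma)$. Apply Lemma \ref{lem:shadow} with a Lipschitz density whose periodization is constant. It shows that the second moment of $\bar q(t)-\bar q(0)$ is $(\sigma^2+o(1))t$.
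\end{proof}

\section{Almost invariant functions}\label{sec:inv}

In this section and the next we work on $X$. A slow disk needs a long time to mix, so we measure separation by
\[
 \rho=|r|s_1s_2,\qquad\text{and put}\qquad G(R)=\{\rho\ge n,\ |r|\le R\}.
\]
On $G(R)$ the energy lies in $I_R=\{e;\ s_1s_2\ge n/R\}$, and both speeds are at least $1/R$. For regular $u$ put
\[
 \Delta(u,R)=\int_{|r|\le R}\Big(|\cX u(x)|+\sum_{i=1}^2s_i\int|u(x')-u(x)|K_i(x,dx')\Big)m(dx).
\]

\begin{Prop}\label{prop:poin}
There is $d_0>0$ such that the following holds for $d<d_0$, large $n$ and integers $R\ge4n$. For each regular $u$ with $|u|\le1$ there is $c_u\in[-1,1]$ with
\[
 \int_{G(R)}|u-c_u|\,dm\le R^C\big(\Delta(u,R^6)+\ve\big).
\]
\end{Prop}

\subsection{Known facts about one disk}

Let $\mu$ be the invariant measure of the collision map of one disk. We use the following facts. Facts (Y1)--(Y3) come from Young's construction (\S\S1, 3 and 8 of \cite{Yo}).
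\begin{itemize}
\item[(Y1)] There is a compact set $\Lambda$ with $\mu(\Lambda)>0$, formed by the intersections of a family $\Gamma$ of homogeneous stable manifolds, called \emph{leaves}, with a family of unstable manifolds. Each leaf meets each of the latter exactly once. Up to bounded factors, $\mu|_\Lambda$ is the product of a non-atomic probability measure $\nu$ on $\Gamma$ and a non-atomic measure on the unstable family.
\item[(Y2)] The Markov return to $\Lambda$ induces a full branch Gibbs--Markov map of $(\Gamma,\nu)$. Each sequence of symbols determines one leaf, and distinct sequences give distinct leaves. Leaves sharing $k$ initial symbols are $Ce^{-ck}$-close, and $\nu[ww']\asymp\nu[w]\nu[w']$ for words $w,w'$. A symbol determines the scatterers hit until the return, and so the displacement $\kappa\in\bZ$ along the channel.
\item[(Y3)] The return time has exponential tails, and the invariant measure of the tower projects to $\mu$. In particular, the states whose backward orbit misses $\Lambda$ for time $t$ have $m_1$-measure at most $Ce^{-ct}$.
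\item[(Y4)] Stable holonomies between uniformly regular unstable curves have bounded Jacobians (Theorem 5.42 of \cite{CM}). Let $\lambda(\gamma)$ be the $\nu$-measure of the leaves on a fixed side of $\gamma$. It follows that $\lambda$ is Lipschitz on the union of the leaves, inside the solid rectangle spanned by $\Lambda$. It carries $\nu$ to Lebesgue measure on $[0,1]$.
\item[(Y5)] Two points of one stable (unstable) manifold have exponentially asymptotic forward (backward) flow orbits, after a bounded time shift. Around a quadrilateral of such manifolds, the shifts add up to a fixed non-zero multiple of the enclosed signed $\mu$-area (Lemma 6.40 of \cite{CM}).
\item[(Y6)] The planar Lorentz process is ergodic \cite{Si,Pe}. Hence so is the flow on $\widetilde\Omega$.
\end{itemize}
The displacement $\kappa$ has mean zero, and its sums satisfy a non-degenerate central limit theorem because $\sigma>0$. In particular $\kappa$ takes both signs.

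\subsection{Fixed energies}

\begin{Lem}\label{lem:hopf}
For $u,n,R$ as in Proposition \ref{prop:poin}, there are functions $U_\pm:I_R\to[-1,1]$ such that
\[
 \int_{G(R^5)\cap\{e\in I_R\}}|u-U_{\sgn r}(e)|\,dm\le R^C\big(\Delta(u,R^6)+\ve\big).
\]
\end{Lem}

\begin{proof}
Fix $e\in I_R$ and the sign of $r$, and regard $u$ as a function of $(z_1,z_2)$. Write $\Delta(u,R^6)=\int\Delta_e\,de$. Call a quantity \emph{small} if it is at most $R^C(\Delta_e+\ve)$. Given a measure on pairs $(x,x')$ whose marginals are at most $R^Cm_1\times m_1$, write $x\approx x'$ if the integral of $|u(x)-u(x')|$ is small.

Put $l=c_1n$. While one disk travels a distance $l$, the coordinate $r$ changes by at most $2l/(s_1s_2)$. Only boundedly many such moves are nested below. For small $c_1$, all states therefore stay in $n/(2s_1s_2)\le|r|\le R^6$, where the disks do not interact. Each step is proved on a range of $r$ slightly larger than the next step needs.

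\emph{Step 1: stable and unstable moves.} Integrating $|\cX u|$ gives $x\approx\Phi_tx$ for the times in question. Suppose that $x,x'$ differ only in $z_1$, by at most $\ve^2$, and that disk 1 is farther than $2\ve$ from the scatterers. Then $K_1(x,\cdot)$ and $K_1(x',\cdot)$ are $O(\ve)$-close in total variation, so $x\approx x'$.

Now let $p,p'$ lie on one stable or unstable manifold in a copy of $\Lambda$, each with law at most $C\mu$. Let $t$ be uniform on $[0,l/2]$, possibly shifted by a bounded amount, and let $h$ be the shift in (Y5). Run both disks forward, respectively backward, for time $l/s_1$. The two states are then $Ce^{-cl}$-close, except on a boundary layer of small measure. Thus
\begin{equation}\label{link}
 (\phi_tp,z_2)\approx(\phi_{t+h}p',z_2).
\end{equation}

\emph{Step 2: moving one disk alone.} Let $\omega(h)$ be the $L^1$ norm of $u(\phi_hz_1,z_2)-u(z_1,z_2)$. Take independent $p,p',p''$ with the normalized law $\mu|_\Lambda$. Go from $p$ to $p'$ along a stable and an unstable manifold, go around the quadrilateral with opposite corners $p',p''$, and return to $p$ by the first route. The net time shift $D=D(p',p'')$ is independent of $p$. By (Y1), (Y3) and \eqref{link}, $\bE\,\omega(D)$ is small.

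The law of $D$ is absolutely continuous. Indeed, fix three sides and vary the remaining stable side $\gamma$. By (Y1) and (Y5), $|D(\gamma)-D(\gamma')|\ge c'|\lambda(\gamma)-\lambda(\gamma')|$, where $c'>0$ for almost every choice of the unstable sides.

So $\int_S\omega$ is small for some fixed bounded set $S$ of positive length. There is $h_0>0$ with $|S\cap(S+h)|\ge|S|/2$ for $|h|\le h_0$. By the triangle inequality, $\omega(h)$ is small for $|h|\le h_0$, and then for $|h|\le l$.

\emph{Step 3: constancy.} Let $\Lambda_k$ be the flow box of a fixed small height over the copy of $\Lambda$ in cell $k$. By \eqref{link} and Step 2, $(z,z_2)\approx(z',z_2)$ for independent uniform $z,z'\in\Lambda_k$. The same statements hold for disk 2. Hence the $L^1$ distance between $u$ and its mean $u_k$ on $\Lambda_k\times\Lambda_0$ is small.

By (Y6), $m_1(\Lambda_0\cap\phi_{-h}\Lambda_1)>0$ for some fixed $h$. So $|u_{k+1}-u_k|$ is small by Step 2. There are only polynomially many $k$, so all $u_k$ in our range differ from one of them, $U_\pm(e)$, by small amounts.

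Finally, let $h$ be uniform on $[0,l]$. By (Y3), $\phi_{-h}z\in\bigcup_k\Lambda_k$ with probability at least $c/l$, except for a proportion $Ce^{-cl}$ of the states $z$. Apply Step 2 to both disks, and integrate over $e$.
\end{proof}

\subsection{Changing the energies}

We need polynomially many orbits that come from far away, exchange energy in one collision, and escape. We build them around a crossing of two point particles.

Say that a half-orbit of one disk \emph{drifts to the right} if it has the following form. After a segment without grazing collisions, it hits a leaf in the interior of the solid rectangle. The symbols of that leaf are a finite word followed by an infinite concatenation of two fixed words, each of positive total displacement. Drifting to the left is defined in the same way. A backward half-orbit is read with its velocity reversed.

Consider such a half-orbit starting at an interior point $p$. Pull the nearby leaves back along its first segment. Each becomes a converging bundle of rays over a fixed disk about $p$, with curvature between two positive constants. The direction field of the bundle is $-\nabla B$, where $B$ is $C^2$, $|\nabla B|=1$ and $B(p)=0$. We call $B$ the \emph{potential} of the leaf. It is convex, and uniformly so across the rays. By (Y2), the potentials of leaves sharing $k$ initial symbols are $Ce^{-ck}$-close in $C^1$.

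\begin{Lem}\label{lem:cross}
Let $s_1,s_2\ge0$ and $s_1^2+s_2^2=1$. There are unit speed orbits $\gamma_1,\gamma_2:\bR\to\widetilde Q$ crossing transversally at an interior point $p=\gamma_1(0)=\gamma_2(0)$, such that:
\begin{enumerate}
\item[\rm(i)] the forward half of $\gamma_1$ and the backward half of $\gamma_2$ drift to the right, and the other two halves drift to the left;
\item[\rm(ii)] $\gamma_1(s_1t)\ne\gamma_2(s_2t)$ for $t\ne0$.
\end{enumerate}
\end{Lem}

\begin{proof}
Start from a typical transversal crossing, so that all four half-orbits hit $\Lambda$. For each of them keep a long initial word, and continue it by all concatenations of two distinct words of equal length whose displacements have the required sign. This gives four Cantor sets of leaves. A forward bundle and a reversed backward bundle have curvatures of opposite signs, so they share exactly one nearby ray. Thus each choice of four leaves gives a crossing pair satisfying (i).

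By the drift and by transversality, a violation of (ii) has $|t|$ in a fixed compact subset of $(0,\infty)$. Crossing pairs form a four-dimensional manifold, with coordinates $p$ and the two initial angles. At a zero of $\gamma_1(s_1t)-\gamma_2(s_2t)$, the derivative with respect to $t$ and the angles has rank two, for the following reasons. The derivative in $t$ is the relative velocity, which is non-zero because the initial states differ. If $s_i>0$, the derivative in the $i$th angle is a non-zero normal to $\gamma_i$, because dispersing billiards have no conjugate points. Either two such normals are independent, or the relative velocity is orthogonal to one of them. If the meeting is on a scatterer, use the extended incoming segments.

The pairs violating (ii) therefore lie in finitely many compact pieces of $C^1$ hypersurfaces. Varying one leaf at a time moves the pair along four $C^1$ curves with independent tangents, namely the stable and unstable directions of the two orbits. One of these curves is transverse to a given hypersurface. Since the Cantor sets have no isolated points, each hypersurface is nowhere dense in their product. So some choice satisfies (ii).
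\end{proof}

The states at a collision of the two disks form a six-dimensional cross-section. Liouville measure induces on it the \emph{flux measure}, whose density is proportional to the normal speed. Let $e,e'$ be the energies of disk 1 before and after the collision, and put
\[
 J_R=\{(e,e')\in I_R^2\;;\;R^{-4}\le|e-e'|\le R^{-3}\}.
\]

\begin{Lem}\label{lem:gadget}
There is $d_0>0$ such that, for $d<d_0$ and large $R$, there is a set $\cG$ of collision states with the following properties.
\begin{enumerate}
\item[\rm(a)] The disks have no other mutual collision for $|t|\le R^4+1$. For $t\in[R^4,R^4+1]$ we have $r(-t)\le-R$ and $r(t)\ge R$.
\item[\rm(b)] The image under $(e,e')$ of the flux measure on $\cG$ is carried by $J_R$, and is at least $R^{-C}de\,de'$ there.
\end{enumerate}
\end{Lem}

\begin{proof}
By the drift, a pair from Lemma \ref{lem:cross} satisfies (ii) for all energies in a closed neighbourhood of the given one. The interiors of finitely many such neighbourhoods cover $[0,1]$. For large $R$, both coordinates of any point of $J_R$ lie in one of them. It suffices to treat one neighbourhood, with its pair $\gamma_1,\gamma_2$.

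\emph{Step 1: many escaping leaves.} Consider a half-orbit drifting to the right; the other case is symmetric. Let $j=R^2$ or $j=R^6$. By the central limit theorem, the words of length $j$ with total displacement at least $\sqrt j$ have measure at least $c$. By (Y3), this remains so if we require all return times to be at most $C\log R$. Each such word has a cyclic rotation whose partial displacements are all non-negative. By (Y2), rotation changes the measure by a bounded factor. So these rotated words have total measure at least $c/j$.

Keep the first $\lceil K\log R\rceil$ symbols of the given leaf, with $K$ a large constant. Follow them by any rotated word of length $R^2$, and then by any of length $R^6$. We obtain a set $\Gamma_R$ of leaves with $\nu(\Gamma_R)\ge R^{-C}$. Their potentials are within $R^{-2}$ of the original one.

The initial symbols produce a displacement of order $K\log R$, which exceeds any retreat within a later symbol. Hence there are $C_0,l_0$, independent of $R$, such that the displacement from $p$ along these bundles, after path length $l\le R^5$, is
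\begin{equation}\label{escape}
 \ge-C_0\ \text{ always},\qquad\ge C_0+2\ \text{ if }l\ge l_0,\qquad\ge R\ \text{ if }l\ge R^3 .
\end{equation}

\emph{Step 2: any four leaves can be joined by a collision.} Choose a leaf from each of the four sets $\Gamma_R$. Let $B_i^-$ and $B_i^+$ be the backward and forward potentials of disk $i$. Let $(e,e')\in J_R$, with corresponding speeds $s_i,s_i'$. Then $s_i\ge1/R$ and $|s_i-s_i'|\le R^{-2}$. For a small $\varrho$, minimize
\[
 H(q_1,q_2)=\sum_{i=1}^2\big(s_iB_i^-(q_i)+s_i'B_i^+(q_i)\big)
 \quad\text{over}\quad|q_i-p|\le\varrho,\ \ |q_1-q_2|\le d .
\]
We have $H(p,p)=0$. For the original leaves, $B_i^-+B_i^+\ge c\dist(\cdot,\ell_i)^2$ near $p$, where $\ell_i$ is the line of $\gamma_i$ through $p$. These two lines are transversal. So if $d/\varrho$ is small and some $|q_i-p|=\varrho$, then
\[
 H\ge c\varrho^2R^{-1}-CR^{-2}>0
\]
for large $R$. At a minimum, therefore, only the constraint $|q_1-q_2|\le d$ can be active.

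Put $v_i=s_i\nabla B_i^-(q_i)$ and $v_i'=-s_i'\nabla B_i^+(q_i)$ at a minimum. The multiplier rule gives
\[
 v_1'-v_1=a(q_1-q_2)=-(v_2'-v_2),\qquad a\ge0 .
\]
Since $e\ne e'$, we have $a>0$, and so $|q_1-q_2|=d$. The total energy is conserved, so this is precisely the elastic collision law. The four half-orbits lie on the chosen leaves. The normal speed is $|v'-v|/2\ge R^{-4}/4$.

\emph{Step 3: no other collision.} Let $\cG$ consist of the collision states with $|q_i-p|\le\varrho$, with $(e,e')\in J_R$ in our neighbourhood, and with the four half-orbits on leaves of the four sets $\Gamma_R$. Let $t_0$ be half the distance from $p$ to the scatterers, and take $\varrho<t_0$.

For $0<|t|\le t_0$ the disks are in free flight and are separated. For $t_0\le|t|\le2l_0$ they follow $\gamma_1,\gamma_2$, with an error that tends to zero with $\varrho$ and $1/R$. By (ii) and compactness, they do not collide if $\varrho$ and $d$ are small. For $2l_0\le|t|\le R^4+1$, the faster disk has travelled at least $l_0$, and \eqref{escape} gives $|r|\ge2$. At $|t|\ge R^4$ both have travelled at least $R^3$. This proves (a). We fix $\varrho$ and then $d_0$, independently of $R$.

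\emph{Step 4: the measure.} Map a state of $\cG$ to $(\lambda_1,\dots,\lambda_4,e,e')\in\bR^6$, where the $\lambda_j$ are the values of $\lambda$ on its four leaves. This map is $CR$-Lipschitz, by (Y4) and because the speeds are at least $1/R$. Let $J\subset J_R$ be a Borel set in our neighbourhood. By Step 2, the image of $\cG\cap\{(e,e')\in J\}$ contains the product of $J$ with the four sets $\lambda(\Gamma_R)$. So it has volume at least $R^{-C}|J|$. The Lipschitz bound and the lower bound on the normal speed give (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poin}]
For $x\in\cG$ and $t\in[R^4,R^4+1]$, the states $\Phi_{\pm t}x$ lie in $G(R^5)$. Under the product of the flux measure and $dt$, their laws are at most $Cm$. Integrating $|\cX u|$ between them, and using Lemmas \ref{lem:hopf} and \ref{lem:gadget}, we get
\[
 \iint_{J_R}|U_-(e)-U_+(e')|\,de\,de'\le R^C\big(\Delta(u,R^6)+\ve\big).
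\]
Any two points of $I_R$ within $R^{-3}/4$ of each other are linked in $J_R$ to a common set of length at least $cR^{-3}$. Chain $O(R^3)$ overlapping intervals. It follows that $U_-$, and then $U_+$, is close in $L^1$ to one constant, with a polynomial loss. Lemma \ref{lem:hopf} completes the proof.
\end{proof}

\section{Time averages and bound states}\label{sec:bound}

From now on $d<d_0$. Since $s_1s_2\le a$ on a set of energies of length $O(a^2)$,
\begin{equation}\label{mass}
 m(\rho\le R)\le CR,\qquad m(\rho\le R,\ |r|\ge R')\le CR^2/R'\qquad(R,R'\ge1).
\end{equation}
Where $\rho>1$ there are no mutual collisions, and $|\cX\rho|\le1$.

\begin{Lem}\label{lem:energy}
Let $|g|\le1$, $M\ge1$, and $u=A_Mg$ or $u=A_M^*g$. For $R\ge n$,
\[
 \Delta(u,R)\le R^C\big(M^{-1/4}+\ve^{1/2}\big).
\]
\end{Lem}

\begin{proof}
By reversal it suffices to treat $u=A_M^*g$, for which $|\cL^*u|\le2/M$. Since always $\Delta(u,R)\le CR$, we may assume $\sqrt M\ge10(R+n^2)$. Let $\vartheta\ge0$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
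\[
 w=\vartheta\big((r+\chi(z_1)-\chi(z_2))/\sqrt M\big).
\]
This function equals $1$ for $|r|\le R$. Taylor's formula and Lemma \ref{lem:corr} give $\|\cL w\|_1\le C(n^4M^{-1/2}+\ve)$. By invariance of $m$,
\begin{align*}
 \int w(x)\sum_i\frac{s_i}n\int(u(x')-u(x))^2K_i(x,dx')\,m(dx)
 &=\int u^2\cL w\,dm-2\int wu\,\cL^*u\,dm\\
 &\le C(n^4M^{-1/2}+\ve).
\end{align*}
The Cauchy--Schwarz inequality bounds the kick terms in $\Delta(u,R)$. The bound on $\cX u$ then follows from that on $\cL^*u$.
\end{proof}

The next two statements concern the deterministic flow. Put
\[
 E(R,M)=\{x\in X\;;\;\rho(\Phi_tx)<R\text{ for all }t\in[0,M]\}.
\]

\begin{Lem}\label{lem:exit}
There are $c_2\in(0,1)$ and $C_2$ such that, for large $k$, $R\ge k$ and $M\ge1$,
\[
 m\big(\{\rho\ge k\}\cap E(R,M)\big)\le R^{C_2}\big(M^{-c_2}+e^{-c_2\sqrt k}\big).
\]
\end{Lem}

\begin{proof}
Use kicks with $n=k-1$. Since $E(R,M)$ decreases in $M$, we may assume $M\le\ve^{-a}$ for a small $a$. Let $R'=\lceil M^a\rceil$. We may assume $R'\ge4R$, since otherwise \eqref{mass} suffices.

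Put $u=A_M1_{\{\rho\le R+1\}}$, so that $\int u\,dm\le CR$. For small $a$, Proposition \ref{prop:poin} and Lemma \ref{lem:energy} give $\int_{G(R')}|u-c_u|\,dm\le C/R'$. Since $m(G(R'))\ge cR'$, we have $c_u\le CR/R'$. Thus
\[
 \int_{G(R')\cap\{\rho\le R+1\}}u\,dm\le CR^2/R'.
\]
Apply Lemma \ref{lem:shadow} to a density whose projection to $X$ is constant, of order $1/R'$, on $\{|r|\le R'\}$. Suppose the deterministic orbit starts in $\{\rho\ge k,\ |r|\le R'-1\}\cap E(R,M)$. Then the kicked orbit starts in $G(R')\cap\{\rho\le R+1\}$ and has $\rho\le R+1$ at any given time in $[0,M]$, up to an event of probability $O(\ve^c)$. So that set has measure at most $CR^2/R'+CR'\ve^c$. The part with $|r|>R'-1$ is bounded by \eqref{mass}.
\end{proof}

Define the invariant set of \emph{bound states} by
\begin{equation}\label{defB}
 \cB=\Big\{x\in X\;;\;\liminf_{t\to\infty}\frac{\log\big(1+\sup_{0\le u\le t}\rho(\Phi_ux)\big)}{\log t}=0\Big\}.
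\end{equation}

\begin{Prop}\label{prop:bound}
The set $\cB$ has finite measure and is invariant, modulo null sets, under $v\mapsto-v$. Moreover
\[
 m\big(E(n+1,\exp n^{1/8})\setminus\cB\big)\to0,\qquad n\to\infty .
\]
\end{Prop}

\begin{proof}
Let $p=4/c_2$ and $A\ge pC_2$. Let $k$ be large, depending on $A$, and put $k_j=k^{p^j}$. By Lemma \ref{lem:exit}, the set
\[
 F_j=\{\rho\ge k_j-1\}\cap E(k_{j+1},k_{j+1}^A)
\]
has measure at most $2k_j^{-3A}$. Let $N_k$ be the union of $\Phi_{-t}F_j$ over $j\ge0$ and integers $0\le t\le2k_j^A$. Then $m(N_k)\le k^{-A}$.

Suppose that $\rho(x)\ge k$ and $x\notin N_k$. By induction, the orbit has $\rho\ge k_j-1$ at some integer time not exceeding $2k_j^A$, for every $j$. So $\sup\rho$ grows at least like a fixed power of time, and $x\notin\cB$. Hence
\[
 m(\cB\cap\{\rho\ge k\})\le k^{-A}
\]
for all large $A$ and all $k$ large enough. With \eqref{mass}, this shows that $m(\cB)<\infty$ and that $\rho$ has all moments on $\cB$. By invariance and the Borel--Cantelli lemma, $\rho(\Phi_{-t}x)\le t^{o(1)}$ for almost every $x\in\cB$. This gives the invariance under reversal.

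For fixed $k$ and large $n$, the part of $E(n+1,\exp n^{1/8})$ in $\{\rho\ge k\}$ lies in $N_k$. Each $x\notin\cB$ is outside $E(n+1,\exp n^{1/8})$ for all large $n$. Apply dominated convergence on $\{\rho<k\}$, and let $k\to\infty$.
\end{proof}

For the rest of the paper we fix the scales
\[
 n=(\log L)^3,\qquad M=\exp n^{1/4}.
\]
Thus $M=L^{o(1)}$, while $\ve$ is smaller than every power of $1/L$. The following is the loss of memory at the junction.

\begin{Prop}\label{prop:junction}
Let $|g|\le1$, and $u=A_Mg$ or $u=A_M^*g$. There is $c_u\in[-1,1]$ such that, uniformly in $g$,
\[
 \int_{\{|r|\le n^4\}\setminus\cB}|u-c_u|\,dm\to0,\qquad n\to\infty .
\]
\end{Prop}

\begin{proof}
Put $M_1=\exp n^{1/8}$ and $R=\lceil3M_1\rceil$, and take $c_u$ from Proposition \ref{prop:poin}. By Proposition \ref{prop:bound}, we may discard $E(n+1,M_1)$. Every remaining point reaches $G(R)$ at some integer time $t\le M_1$. Summing over $t$ and using invariance, we bound the remaining integral by
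\[
 (M_1+1)\Big(\int_{G(R)}|u-c_u|\,dm+M_1\Delta(u,R)\Big)\le R^C\big(M^{-1/4}+\ve^{1/2}\big),
\]
which tends to zero.
\end{proof}

\section{Proof of the limit theorem for $N$ disks}\label{sec:pf}

We first construct approximate martingales for two kicked disks. Let $\zeta(r)$ be smooth, equal to $0$ for $|r|\le n^2$ and to $1$ for $|r|\ge2n^2$, with $|\zeta'|\le2n^{-2}$. Let $w(r)$ be smooth, equal to $0$ for $|r|\le1$ and to $|r|$ for $|r|\ge2$. Write $\chi_i=\chi(z_i)$. Consider
\begin{equation}\label{Psi}
 \Psi=\bar q_1+\zeta(r)\chi_1\qquad\text{or}\qquad
 \Psi=\psi(\theta)\big(w(r)+\sgn(r)\zeta(r)(\chi_1-\chi_2)\big),
\end{equation}
where $\psi$ is balanced. Both are regular, and $\cL\Psi$ is a function on $X$.

\begin{Lem}\label{lem:harm}
For each $\Psi$ in \eqref{Psi} there is a regular function $\Xi$ on $X$, supported in $\{|r|\le4M\}$ and bounded by $CM$, such that
\[
 \cL(\Psi+\Xi)=b1_\cB+b',\qquad|b|\le C,\qquad\int_{|r|\le L^2}|b'|\,dm\to0 .
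\]
\end{Lem}

\begin{proof}
Let $\vartheta(r)$ equal $1$ for $|r|\le3n^2$ and $0$ for $|r|\ge3n^2+1$, and be linear in between. Put $b=\vartheta\cL\Psi$. It is bounded uniformly in $n$, because $|\zeta'\chi|\le2$. By Lemma \ref{lem:corr}, $|\cL\Psi-b|$ has integral $O(\ve)$ per unit length in $r$.

We claim that
\begin{equation}\label{mean}
 \int b\,dm\to0,\qquad\int_\cB b\,dm\to0 .
\end{equation}
For the second function in \eqref{Psi}, invariance gives
\[
 \int b\,dm=\int\Psi\,\cL^*\vartheta\,dm=-\int\Psi\,\vartheta'(r)(\bar v_1-\bar v_2)\,dm+o(1).
\]
Each of the two slabs on which $\vartheta'\ne0$ is a fundamental domain for $\Omega\times\Omega\times[0,1]$. The term containing $w$ is odd under reversal and integrates to zero. What remains is
\[
 m_1(\chi\bar v)\int_0^1(s_1+s_2)\big(\psi(+,e)+\psi(-,e)\big)de ,
\]
which vanishes by \eqref{bal}. For the first function, $\int\vartheta\bar v_1\,dm=0$ by reversal. The same computation for $\zeta\chi_1$ gives opposite contributions from the two slabs.

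On $\{|r|\le n^2-1\}$, the function $b$ is odd under reversal up to $O(\ve)$. Since $\cB$ is symmetric and has finite measure, the second half of \eqref{mean} follows.

By duality, \eqref{mean} and Proposition \ref{prop:junction},
\[
 \|A_M(b1_{\cB^c})\|_1=\sup_{|g|\le1}\int_{\cB^c}b\,A_M^*g\,dm\to0 .
\]
Put $\Xi_0=\int_0^M(1-t/M)P_t(b1_{\cB^c})\,dt$. Then $\cL\Xi_0=-b1_{\cB^c}+A_M(b1_{\cB^c})$. To reach the support of $b$ from $|r|\ge3M-1$ within time $M$ takes at least $M/\ve$ kicks. So $\Xi_0=O(M\ve)$ there. Multiply $\Xi_0$ by a cut-off between $|r|=3M$ and $|r|=4M$ to obtain $\Xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By approximation in total variation, we may take $f$ Lipschitz, with compact support away from the diagonals. Averaging over the periodic cells shows that $Y^L(0)$ converges to the stated initial law.

We first treat the kicked process. Fix $T$, and fix $\delta$ so small that initially $|y|<1/\delta$ and all distances exceed $2\delta$. Let $\tau=L^2(\tau_\delta\wedge T)$, with $\tau_\delta$ computed from $y^L$. Constants may now depend on $f,T,\delta$.

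Let $x_{ij}\in X$ be the state of disks $i,j$, with their velocities rescaled to total energy one. The density of the process is at most $CL^{-N}$ at all times. Integrating out the remaining variables gives, for $g\ge0$,
\begin{equation}\label{occ}
 \bE\int_0^\tau g(x_{ij}(t))\,dt\le CL\int_{|r|\le L^2}g\,dm .
\end{equation}
The same bound holds for the flow, for the times up to $L^2T$ at which $|\bar q|\le2L/\delta$.

\emph{Step 1: bound states are avoided.} We claim that
\begin{equation}\label{noB}
 L^{-1}\int_0^\tau1_\cB(x_{ij}(t))\,dt\to0\quad\text{in probability}.
\end{equation}
Approximate $1_\cB$ in $L^1(m)$ by a compactly supported Lipschitz function $g\ge0$. By \eqref{occ}, for either dynamics, replacing $1_\cB$ by $g$ costs $C\|g-1_\cB\|_1$ in mean. Under the coupling of Lemma \ref{lem:shadow}, the time integrals of $g$ for the two dynamics differ by $o(1)$ in probability. Here the times at which $e_i+e_j<\ve^c$ are negligible, by the density bound. So it suffices to show that, with probability tending to one, the coupled deterministic pair avoids $\cB\cap\operatorname{supp}g$ before $\tau$.

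Before $\tau$, this pair meets no third disk while $|r|\le\delta L/2$. During such a period its membership of $\cB$ cannot change. To reach $\cB\cap\operatorname{supp}g$, it must therefore cross $\{\delta L/4\le|r|\le\delta L/2\}$ inside $\cB$. This takes time at least $\delta L/8$. By \eqref{occ}, the probability is at most $Cm(\cB\cap\{|r|\ge\delta L/4\})+o(1)$, which tends to zero. This proves \eqref{noB}.

\emph{Step 2: the positions.} Let $\Xi$ belong to the first function in \eqref{Psi}, and put
\[
 \Psi_i=\bar q_i+\chi_i+\sum_{j\ne i}\big((\zeta(\bar q_i-\bar q_j)-1)\chi_i+\Xi(x_{ij})\big)=\bar q_i+O(M).
\]
Before $\tau$ at most one term of the sum is non-zero, and the corresponding pair is isolated. On functions of an isolated pair, the generator is $\sqrt{e_i+e_j}$ times the two-disk generator. Lemmas \ref{lem:corr} and \ref{lem:harm}, with \eqref{occ} and \eqref{noB}, give $\int_0^\tau|\cL\Psi_i|\,dt=o(L)$ in probability. Thus, uniformly up to $\tau$,
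\[
 \bar q_i(t)-\bar q_i(0)=\mathsf M_i(t)+o(L)\quad\text{in probability},
\]
where $\mathsf M_i$ is a martingale with jumps $O(M)$.

The times at which some pair is within $4M+1$ have expected total length $O(ML)$. They contribute $O(M^3L)=o(L^2)$ to the predictable brackets. At all other times,
\[
 d\langle\mathsf M_i,\mathsf M_j\rangle=\delta_{ij}\,s_i\,\varsigma(z_i)\,dt .
\]
Apply Dynkin's formula to
\[
 \prod_{j\ne i}\zeta(\bar q_i-\bar q_j)\int_0^{n^2}P^1_t\big(\varsigma-m_1(\varsigma)\big)(z_i)\,dt ,
\]
which is bounded by $n^C$. With Lemma \ref{lem:corr} and \eqref{occ}, it shows that $\int s_i(\varsigma(z_i)-m_1(\varsigma))\,dt$ is $O(n^CL)$ in probability, uniformly up to $\tau$. Hence
\[
 \langle\mathsf M_i,\mathsf M_j\rangle(t)=\delta_{ij}\,\sigma^2\int_0^ts_i\,du+o(L^2).
\]
So the stopped processes $y^L$ are tight, with continuous limits (Theorem VI.4.13 of \cite{JS}).

\emph{Step 3: identification.} Energy passes only between disks in contact. If each $y_i^L$ oscillates by at most $a$ on a time interval, the measure $\sum e_i\delta_{y_i^L}$ moves by at most $CN(a+1/L)$ in Wasserstein distance. So the stopped processes $Y^L$ are also tight, with continuous limits.

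Consider a subsequential limit, up to its time $\tau_{2\delta}$. The density bound and conservation of energy give (M0). In particular it spends no time on the diagonals, so $\int\sqrt{e_i}\,dt$ is an a.s.\ continuous functional. Step 2 gives (M1).

For (M2), use the second function in \eqref{Psi}. While the pair $\{i,j\}$ is isolated, Lemma \ref{lem:harm}, \eqref{occ} and \eqref{noB} show that
\[
 L^{-1}(\Psi+\Xi)(x_{ij})=\psi(\theta_{ij})|y^L_i-y^L_j|+o(1)
\]
is uniformly within $o(1)$, in probability, of a martingale with jumps $o(1)$. On this time interval $e_i+e_j$ is constant, and in the limit it is a.s.\ positive. So the right side is a continuous function of the state. The time at which another pair comes within $\delta'$ is an a.s.\ continuous functional for all but countably many $\delta'$. The martingale property passes to the limit (\S IX.1 of \cite{JS}), and extends to all $\delta'$ by optional stopping.

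By Proposition \ref{prop:limit}, the limit has the law of $Y$ up to $\tau_{2\delta}$, and $\bP[\tau_{2\delta}\le T]\to0$ as $\delta\downarrow0$. So the kicked process converges to $Y$.

Finally, Lemma \ref{lem:shadow} transfers to the flow both the convergence of $y^L$ and the finite-dimensional distributions of $Y^L$. The tightness argument at the start of Step 3 applies to the flow as well.
\end{proof}

\section{Proof of the limit theorem for two nearby disks}\label{sec:pf2}

We couple the process, after a time shift, with one that starts at a small macroscopic distance.

\begin{proof}[Proof of Theorem \ref{thm:two}]
Fix $\eta>0$. Up to an error $\eta$ in total variation, the initial law has a compactly supported Lipschitz density. Its projection $f_0$ to $X$ satisfies $\int_\cB f_0\,dm\le\eta$. As in the previous proof, Lemma \ref{lem:shadow} allows us to work with the kicked process.

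Take a second kicked process, with initial law as in Theorem \ref{thm:main}. Choose its $f$ Lipschitz, with support where $|y|\le\delta$, $y_1>y_2$ and $1/4\le e\le3/4$. Let $\tau$ be the first integer time at which it has $|r|\le n^3$. Its limit $Y$ changes the sign of $y_1-y_2$ immediately after reaching the diagonal. So for small $\delta$ and large $L$,
\[
 \bP[\tau>\eta L^2]\le\eta .
\]

On $\{\tau\le\eta L^2\}$, the state at time $\tau$ has a density on $X$ bounded by $CL^2$, as one sees by summing over the values of $\tau$. Outside an event of probability $o(1)$, the total displacement caused by kicks up to time $L^2$ is less than $1$. Off that event the disks have not yet collided, so the law of $e$ has a density bounded independently of $L$.

Wait a further time $2n^2$. During it the disks do not interact, and each travels a distance at least $n^2$. Apply Lemma \ref{lem:corr} to each disk in turn. Up to $o(1)$ in total variation, the projection of the law to $\Omega\times\Omega\times[0,1]$ now has a density bounded independently of $L$. A density on $X$ is dominated by that of its projection. So the state at time $\tau+2n^2$ has, up to $o(1)$, a sub-probability density $f_1$ with
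\[
 0\le f_1\le C,\qquad\operatorname{supp}f_1\subset\{n^3/2\le|r|\le2n^3\},\qquad\int f_1\,dm\ge1-\eta-o(1).
\]
Since $m(\cB)<\infty$, we have $\int_\cB f_1\,dm\to0$. Proposition \ref{prop:junction} gives
\[
 \|A_M^*f_0-A_M^*f_1\|_1=\sup_{|g|\le1}\int(f_0-f_1)A_Mg\,dm\le3\eta+o(1).
\]

Thus, after further delays uniform on $[0,M]$, the two processes can be coupled to coincide in $X$ with probability at least $1-4\eta-o(1)$. From then on they have the same energies and the same increments of position.

The delay of the first process is at most $M=o(L)$, and is negligible. The total time shift of the second is at most $2\eta L^2$. The second process converges to a diffusion $Y$ with $|y(0)|\le\delta$, whose modulus of continuity is tight uniformly in $\delta$. By Proposition \ref{prop:limit}(3), this diffusion converges in law, as $\delta\downarrow0$, to the one started at the origin. Let $L\to\infty$, then $\delta\downarrow0$, and then $\eta\downarrow0$.
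\end{proof}

\end{document}
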